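# Parallel Bipartite Matching and $s$-$t$ Vertex Connectivity in Almost-Quadratic Work and Fourth-Root Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized PRAM algorithm that finds a maximum matching and a minimum vertex cover of an $n$-vertex bipartite graph in $n^{2+o(1)}$ work and $n^{1/4+o(1)}$ depth. The same bounds hold for exact $s$-$t$ vertex connectivity in directed and undirected graphs, whatever its value. On dense graphs the work is almost linear. The best published depth at this work is $\tilde O(\sqrt n)$ [van den Brand, Gholizadeh, Jiang, de Vos, 2025], the iteration count of an interior point method.

## 1 Introduction

The $s$-$t$ vertex connectivity of a graph is the largest number of internally disjoint paths from $s$ to $t$. Computing it is equivalent to maximum bipartite matching. Sequentially, both problems can be solved in almost-linear time [CKL+22].

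**Parallel computing.** A PRAM algorithm is measured by its total number of operations (*work*) and its parallel time (*depth*). Jiang and Yun [JY25] find a global vertex cut of size less than $k$ in $\tilde O(m\,\mathrm{poly}(k))$ work and $\tilde O(\mathrm{poly}(k))$ depth. Building on [BJMY25], they also identify the obstacle when $k$ is polynomial in $n$: maximum matching in *dense* bipartite graphs. This paper is about that obstacle.

**Existing results for parallel matching (Table 1).** Algebraic algorithms have polylogarithmic depth, but they need at least the work of matrix multiplication. With almost-linear work on dense graphs, the best published depth is $\tilde O(\sqrt n)$ [BGJV25]. Smaller depth was recently obtained for dense reachability and shortest paths [ABGS26]. Those algorithms add shortcut edges, which do not preserve disjointness of paths.

| Setting | Work | Depth | Reference |
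|---|---|---|---|
| Algebraic | $\mathrm{poly}(n)$ | $\tilde O(1)$ | [MVV87] |
| Algebraic, size only | $n^{\omega+o(1)}$ | $\tilde O(1)$ | [Lov79, KP91] |
| Sequential | $m^{1+o(1)}$ | $m^{1+o(1)}$ | [CKL+22] |
| Interior point | $\tilde O(m+n^{1.5})$ | $\tilde O(\sqrt n)$ | [BGJV25] |
| **Our result** | $n^{2+o(1)}$ | $n^{1/4+o(1)}$ | |

*Table 1: Algorithms for exact bipartite matching.*

**Our results.** We improve the depth quadratically.

**Theorem 1.1 (Informal version of Theorem 4.1).** *Maximum bipartite matching and $s$-$t$ vertex connectivity can be solved exactly by a randomized PRAM algorithm in $n^{2+o(1)}$ work and $n^{1/4+o(1)}$ depth.*

The depth is still polynomial, so the barrier of [JY25] is lowered but not removed. By sampling $s$ and $t$, the same bounds hold for global vertex connectivity whenever some minimum cut has $n^{1-o(1)}$ vertices on each side. We do not prove them for unbalanced cuts, since the reduction of [BJMY25] controls the number of edges in its instances and our work depends on the number of vertices.

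### 1.1 Technical Overview

**Restricting to DAGs.** Haeupler, Jiang and Saranurak [HJS26] reduce exact maximum flow to approximate maximum flow in DAGs. We need a version that keeps unit vertex capacities and $n^{1+o(1)}$ vertices, and we prove one using expander hierarchies in the spirit of [BBST24, HJS26]. The task becomes this: in a DAG with $F$ disjoint paths, find $\Omega(F)$ of them.

**Restricting $F$ to $\sqrt n$.** Small $F$ is handled algebraically, as in network coding [CLL13]. We use the recent theorem that a $\sqrt n\times n$ matrix and an $n\times n$ matrix can be multiplied in $n^{2+o(1)}$ operations [Uzn26, ABZ26].

**Our techniques: large $F$.** For $F\ge\sqrt n$, a typical path can have $n/F$ vertices, so following paths step by step is too slow. Our main contribution is an algorithm for this range with $\tilde O(\sqrt{n/F})$ depth and $\tilde O(n^2)$ total work. It uses no fast matrix multiplication. Interior point methods for unit capacities [KLS20, AMV20] have a related square-root rate, but it depends on the number of edges, and each of their iterations reads the whole graph.

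## 2 Overview

### 2.1 Warm-up: Few Paths

Give the arcs of the DAG random weights. Minors of the matrix of path sums then detect disjoint paths [Lin73]. For $F\le\sqrt n$, we can compute $F$ rows of this matrix by a blocked triangular solve with $n^{1/4}$ sequential steps. To find the paths, we choose where they leave the first half of the topological order and recurse on both halves. The search method of Karp, Upfal and Wigderson [KUW88] makes this choice in $\tilde O(\sqrt F)$ rounds.

### 2.2 Many Paths: Two Kinds of Arcs

Let $T\approx\sqrt{n/F}$. After about $T$ iterations, a first-order method violates flow conservation by a $1/T$ fraction of the total flow on all arcs. That total can be $n$, which gives error $n/T$. We can only afford $F\approx n/T^2$.

We gain the second factor of $T$ by separating two kinds of arcs, much as Goldberg and Rao [GR98] use lengths zero and one.

* *Slack arcs.* A dual solution shows that every flow of value $F$ puts only $\tilde O(n/T)$ units on these arcs in total. Their error is $\tilde O(n/T^2)$.
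* *Arcs inside expanders.* Both ends of such an arc lie in a sparse expander on which an earlier solution carries about $1/T$ flow per arc. Errors of relative size $1/T$ across every cut can be repaired by an undirected flow that adjusts the earlier solution.

To classify arcs, we sample some and ask for a flow that puts $1/T$ on each. Either many receive this flow, and we extract expanders, or the dual solution makes many of them slack.

The first kind of arc needs an $\ell_1$ guarantee and the second needs an $\ell_\infty$ guarantee. Section 6 obtains both in one run of $\tilde O(T)$ iterations.

### 2.3 Reading Fewer Arcs

We cannot read all $n^2$ arcs in every iteration. As in [BBST24], we use the fact that a path has few arcs that jump far in the topological order. The variables of these arcs can therefore change slowly. We recompute them rarely and sample them in between.

## 3 Preliminaries

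**Basic assumptions.** We assume that $n$ is large, and we pad subproblems with isolated vertices so that they have at least $n$ vertices. Randomized algorithms succeed with high probability. The notation $\tilde O$ hides powers of $\log n$, and $\gamma$ denotes a sufficiently large power of $\log n$. As usual with matrix multiplication, a factor $n^{o(1)}$ means $O(n^\varepsilon)$ for any fixed $\varepsilon>0$. Reals are stored with $O(\log n)$ bits, and we ignore rounding errors $n^{-C}$ for an arbitrarily large constant $C$.

**Linkages and cuts.** Let $X,Y$ be vertex sets of a digraph. A *linkage* is a set of vertex-disjoint paths from $X$ to $Y$, where single-vertex paths are allowed. A *separator* is a vertex set that meets every such path. A *cut* is a partition $(L,S,R)$ with $X\cap R=Y\cap L=\emptyset$ and no arc from $L$ to $R$.

**Lemma 3.1 (Folklore).** *From an $N$-vertex digraph with sets $X,Y$ one can build a bipartite graph on $O(N)$ vertices such that any matching $\mathcal M$ and vertex cover $C$ yield a linkage $\mathcal P$ and a cut $(L,S,R)$ with $|S|-|\mathcal P|\le |C|-|\mathcal M|$. Both steps take $\tilde O(N^2)$ work and $\tilde O(1)$ depth.*

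*Proof.* By attaching pendant vertices, assume that $X\cap Y=\emptyset$, no arc enters $X$, and no arc leaves $Y$. Create $v^+$ for $v\notin Y$ and $v^-$ for $v\notin X$. Add an edge $u^+v^-$ for each arc $uv$, and an edge $v^+v^-$ for each of the $N_0$ vertices outside $X\cup Y$.

The matching describes disjoint paths, cycles and loops. At least $|\mathcal M|-N_0$ of them go from $X$ to $Y$. Put $v$ in $L$ if $v^+$ exists and is not in $C$, in $R$ if $v^-$ exists and is not in $C$, and in $S$ otherwise. This is a cut with $|S|=|C|-N_0$. ∎

**Known algorithms.** Call a connected undirected graph an *expander* if each bipartition $(U,U')$ of its vertices is crossed by at least $\min(|U|,|U'|)/\gamma$ edges. The algorithms in Facts 3.4–3.6 take near-linear work and $\tilde O(1)$ depth.

**Fact 3.2 ([Ope26, Uzn26, ABZ26, KP91]).** Over a prime field of sufficiently large polynomial size, the following take polylogarithmic depth. Products, determinants and inverses of $k\times k$ matrices take $k^{9/4+o(1)}$ work. The product of a $\sqrt k\times k$ matrix and a $k\times k$ matrix takes $k^{2+o(1)}$ work.

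**Fact 3.3 ([ABGS26]).** Single-source reachability in an $n$-vertex digraph takes $\tilde O(n^2)$ work and $O(n^{0.14})$ depth.

**Fact 3.4 (Euler-tour rounding [Coh95]).** A circulation with $O(\log n)$-bit values can be made integral by rounding each value up or down, with one specified arc rounded up.

**Fact 3.5 ([CMGS25]).** The vertices of an undirected graph can be partitioned into sets that induce expanders and together contain at least half of the edges.

**Fact 3.6 ([AKL+24]).** For a connected undirected graph one can compute a laminar family $\mathcal S$ of height at most $\gamma$, containing the vertex set and all singletons, with the following property. Let $c_S$ be the number of edges leaving $S$. Given a demand $d$ with $|d(S)|\le c_S$ for all $S\in\mathcal S$, one can compute a signed flow that routes $d$ and has absolute value at most $\gamma$ on each edge.

**Fact 3.7 (Cut-matching game [KRV09, Lou10]).** On $2k\le\mathrm{poly}(n)$ tokens there is a randomized strategy with $r=O(\log^2 n)$ rounds. In round $i$ it proposes a bisection and receives a permutation matrix $\Pi_i$ that exchanges the two halves. At the end, all entries of $\prod_i (I+\Pi_i)/2$ are $(1\pm o(1))/(2k)$. Each bisection is found by a random projection and sorting.

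## 4 A Framework for Parallel Matching

**Theorem 4.1.** *There is a randomized PRAM algorithm with the following guarantees.*

* *(Correctness) Given an $n$-vertex bipartite graph, it returns a maximum matching and a minimum vertex cover. Given an $n$-vertex directed or undirected graph and nonadjacent vertices $s,t$, it returns a largest set of internally disjoint $s$-$t$ paths and a minimum $s$-$t$ vertex cut.*
* *(Complexity) It uses $n^{2+o(1)}$ work and $n^{1/4+o(1)}$ depth.*

### 4.1 Algorithmic Components

In the next three statements, the input is an $n$-vertex DAG with a topological order and sets $X,Y$.

**Lemma 4.2 (Many paths).** *Given $\sqrt n\le F\le n$, one can find a linkage of size $\Omega(F)$ or a separator of size less than $F$, in $\tilde O(n^2)$ work and $\tilde O(\sqrt{n/F})$ depth.*

**Lemma 4.3 (Few paths).** *One can find a maximum linkage or a linkage of size $\lceil\sqrt n\rceil$, in $n^{2+o(1)}$ work and $n^{1/4+o(1)}$ depth.*

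**Corollary 4.4.** *One can find a linkage of some size $p$ and a separator of size $O(p)$, in $n^{2+o(1)}$ work and $n^{1/4+o(1)}$ depth.*

*Proof.* If Lemma 4.3 returns fewer than $\sqrt n$ paths, reachability in the residual graph gives a minimum separator. Otherwise run Lemma 4.2 for each $F=2^i\sqrt n\le n$. Return the largest linkage and the smallest separator found, counting the whole vertex set as a separator. ∎

A *$\rho$-solver* takes a bipartite graph on $N$ vertices and returns a matching and a vertex cover whose sizes differ by at most $\rho N$. Put $\epsilon=2^{-\lceil\sqrt{\log n}\rceil}$. The next lemma is proved in Appendix A.

**Lemma 4.5 (Decomposition).** *Let $G=(V,E)$ be a digraph on $N\le n^2$ vertices and let $Z\subseteq V$. One can compute a set $Z'$ of size $\tilde O(\epsilon|Z|+\rho N/\epsilon^4)$ and an ordered partition of $V\setminus Z'$ such that:*

* *(Order) No arc goes from a later part to an earlier part.*
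* *(Routing) Suppose we are given ordered pairs, each consisting of two vertices of $Z$ in one part, with each vertex in at most $w$ pairs. Then one can join the pairs by walks in $G$ that visit each vertex $\tilde O(w/\epsilon^2)$ times in total, in $wN^2n^{o(1)}$ work and $\tilde O(1)$ depth.*
* *(Complexity) The construction makes $\tilde O(1/\epsilon)$ calls to a $\rho$-solver on $O(N/\epsilon^2)$ vertices. It uses $N^2n^{o(1)}$ further work and $n^{o(1)}$ further depth.*

### 4.2 Main Algorithm and Analysis (Proof of Theorem 4.1)

By Lemma 3.1 it suffices to treat matching. A $1$-solver is trivial. We turn a $\rho$-solver with $\rho\ge1/n$ into a $(2\Gamma\rho/\sigma)$-solver, where $\sigma=2^{\lceil\log^{3/4}n\rceil}$ and $\Gamma=2^{O(\sqrt{\log n})}$.

**Algorithm.** Start with an empty matching $\mathcal M$. Let $G$ be its residual digraph, with matching edges directed from right to left and other edges from left to right. Let $X$ and $Y$ be the free left and right vertices. Repeat the following steps.

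**Step 1.** Put $Z_0=V$. For $i<h$, apply Lemma 4.5 to $Z_i$ to get $Z_{i+1}$ and a partition $\mathcal V_i$. For a suitable $h=O(\sqrt{\log n})$ we have $|Z_h|=\tilde O(\rho N/\epsilon^4)$. Form $G^+$ from $G$ by adding, for each $i$, *jump arcs* in both directions between any two vertices of $Z_i$ in one part of $\mathcal V_i$.

**Step 2.** For $U\subseteq V$, define a sequence $W_i(U)$ of vertices. The sequence $W_0(U)$ is empty. The sequence $W_{i+1}(U)$ lists, for each part $C$ of $\mathcal V_i$ in order,
$$W_i(U\cap C),\quad Z_i\cap U\cap C,\quad Z_i\cap U\cap C,\quad W_i(U\cap C).$$
A *block* is $W_h(V)$ followed by a list of $Z_h$. It contains each vertex $O(2^h)$ times.

Concatenate $\sigma$ blocks. Let $D$ be the DAG on the positions of this sequence, with an arc from a position to a later one whenever their vertices form an arc of $G^+$. Apply Corollary 4.4 to $D$, with all copies of $X$ and $Y$ as the two sets. It returns $p$ paths and a separator $S_D$ of size $O(p)$.

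**Step 3.** Project the paths to $G^+$ and replace their jump arcs using (Routing). The resulting walks visit each vertex $\tilde O(\sigma2^h/\epsilon^2)$ times. Scale them down and apply Fact 3.4. This gives a linkage $\mathcal P$ in $G$ with $p/\sigma\le 2^{O(\sqrt{\log n})}|\mathcal P|$.

**Step 4.** Compute the positions reachable from copies of $X$ in $D-S_D$. For $z\in Z_h$, let $t(z)$ be the first block whose last copy of $z$ is reachable, or $\infty$ if there is none. Let $S_j$ consist of the vertices with a copy in block $j$ that lies in $S_D$, together with all $z$ having $t(z)=j$. Let $S$ be the smallest $S_j$. By averaging,
$$|S|\le(|S_D|+|Z_h|)/\sigma\le\Gamma\,(|\mathcal P|+\rho N/\sigma).\tag{1}$$

**Step 5.** If $|\mathcal P|>\rho N/\sigma$, augment $\mathcal M$ along $\mathcal P$ and repeat. Otherwise, let $U$ be the set reachable from $X$ in $G-S$. Return $\mathcal M$ and the set $C$ consisting of $S$, the left vertices outside $U$, and the right vertices in $U$.

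**Correctness.** We first claim that jumps can shorten any path of $G[U\setminus Z_i]$ to a subsequence of $W_i(U)$ with the same endpoints. This is vacuous for $i=0$. A path avoiding $Z_{i+1}$ visits the parts of $\mathcal V_i$ in order. In each part, jump from its first vertex of $Z_i$ to its last. The remaining portions avoid $Z_i$, so induction applies to them.

Next, each $S_j$ is a separator in $G$. Suppose that a path from $X$ to $Y$ avoids $S_j$, and split it after each vertex of $Z_h$. By the claim, each piece has an image in block $j$ that avoids $S_D$. The first image is reachable.

If a reachable image ends at $z\in Z_h$, then $t(z)\le j$, and so $t(z)<j$ because $z\notin S_j$. A copy of $z$ in an earlier block is therefore reachable, and it has an arc to the image of the next piece. Eventually a copy of $Y$ is reached, which is impossible.

The set $C$ is a vertex cover, since a neighbor of a left vertex in $U$ lies in $U\cup S$. Every vertex of $C\setminus S$ is matched, and no matching edge has both ends in $C\setminus S$. Thus $|C|-|\mathcal M|\le|S|\le2\Gamma\rho N/\sigma$.

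**Complexity.** The number of augmentations still needed is at most $|S|$. By (1), each repetition performs at least a $1/(2\Gamma)$ fraction of them, so there are $O(\Gamma\log n)$ repetitions. Hence the new solver makes $2^{O(\sqrt{\log n})}$ calls to the old one, on graphs larger by a factor $2^{O(\sqrt{\log n})}$.

After $O(\log^{1/4}n)$ levels we have $\rho<1/n$, and the solver is exact on the input. The number of calls and the growth in size are both $2^{O(\log^{3/4}n)}$. Corollary 4.4 and Fact 3.3 give the stated bounds. ∎

## 5 Many Disjoint Paths (Proof of Lemma 4.2)

### 5.1 Algorithm Description

Replace each vertex $v$ by a *vertex arc* $v^-\to v^+$ and each original arc $uv$ by $u^+\to v^-$. Add a source $s$ with arcs to $X^-$ and a sink $t$ with arcs from $Y^+$. Number the nodes topologically by $\pi\in\{0,\dots,2n+1\}$. Put
$$T=\lceil\sqrt{n/F}\rceil,\qquad \Delta=F/10,\qquad q=Cn\log n,\qquad b=F(\mathbf 1_t-\mathbf 1_s),$$
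where $C$ is a large constant. Note that $n/T^2\le F\le4n/T^2$.

The *length* of an arc $e=uv$ is $\ell_e=\max\{1,\,T(\pi_v-\pi_u)/(2n+1)\}$. An arc is *short* if it has length $1$ and is not incident to $s$ or $t$. There are $O(\ell n^2/T)$ arcs of length at most $\ell$.

For a vector $x$ on arcs, let $\partial x$ be its net inflow at each node. A *pseudoflow* is a vector $x\ge0$ that is at most $4$ on vertex arcs. Its *error* is $\|\partial x-b\|_1$.

**Definition 5.1 (Certificate).** A *certificate* is a pair $(\phi,p)$ of vectors on nodes, with $p\ge0$ and $p_s=p_t=0$, such that each arc $uv$ has nonnegative *slack* $p_u+p_v+\phi_u-\phi_v$. Its *gap* is $2\sum_vp_v-b\cdot\phi$.

Slacks and gaps add when certificates are added. The *position certificate* has $p=0$ and $\phi=-T\pi/(2n+1)+\mathbf 1_s-\mathbf 1_t$. Its gap is $(T+2)F=O(n/T)$, and its slack is at least $\ell_e$ on every arc $e$ that is not short.

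**Definition 5.2 (State).** A *state of error $\mathcal E$* consists of:

* **(S1)** A set $A$ of short arcs, and a certificate $\mathcal C_0$ with gap at most $\gamma n/T$ and slack at least $\ell_e$ on every arc $e\notin A$.
* **(S2)** A set $M$ of $\tilde O(n)$ short arcs, partitioned into expanders when directions are ignored. Each arc of $A$ has both ends in one of these expanders. The expanders may share nodes.
* **(S3)** A pseudoflow $x^0$ of error at most $\mathcal E$, with $x^0_e\ge1/(\gamma T)$ on all but at most $T\mathcal E$ arcs of $M$.

**Lemma 5.3 (Subroutine Probe).** *Suppose we are given a state of error $\mathcal E$ and a set $H$ of short arcs, with $H=\emptyset$ or $T\Delta\le|H|\le2q$. In $\tilde O(n^2)$ work and $\tilde O(T)$ depth, one can find a certificate with negative gap or a pseudoflow $x^*$ of error at most $\mathcal E/2+2\Delta$. In the second case, if $H\neq\emptyset$, one of the following also holds.*

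* *(Covered) At least $|H|/8$ arcs of $H$ have $x^*_e\ge1/(16T)$.*
* *(Slack) We obtain a certificate with gap at most $8|H|/T$ and slack at least $1$ on at least $|H|/8$ arcs of $H$.*

**A phase.** A phase builds a new state, using the old state in all its calls to Probe. If a call finds a negative gap, the whole algorithm stops.

**Step 1.** Call Probe with $H=\emptyset$. Let $R$ be the set of all short arcs, let $A'=M'=\emptyset$, and let $\mathcal C_0'$ be the position certificate.

**Step 2.** While $|R|\ge T\Delta$, form $H$ by keeping each arc of $R$ independently with probability $\min\{1,q/|R|\}$, and call Probe.

* In case (Slack), add the returned certificate to $\mathcal C_0'$. Remove from $R$ the arcs on which it has slack at least $1$.
* In case (Covered), apply Fact 3.5 to the arcs of $H$ with $x^*_e\ge1/(16T)$. Add the resulting expanders to $M'$. Move every arc of $R$ with both ends in one of them from $R$ to $A'$.

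**Step 3.** Add each remaining arc of $R$ to $A'$, and to $M'$ as a one-arc expander. The new pseudoflow is the average of those returned in this phase.

To obtain the first state, run a phase without calling Probe, treat every sampled arc as covered, and take $x^0=0$ and $\mathcal E=n^2$. Then run $O(\log n)$ phases.

### 5.2 Missing Proofs

Probe uses the following solver, which is proved in Section 6. It approximately maximizes $c\cdot z-\|\mathbf Qz-b\|_1$ subject to $z\ge0$, $\mathbf Pz\le\mathbf 1$ and $\mathbf Ez=0$.

**Lemma 5.4 (Solver).** *Let $\mathbf P,\mathbf E,\mathbf Q$ be matrices with column set $J$ and with $|\mathbf E|\le\mathbf P$ entrywise. Let $b,c,\ell$ be vectors, $\Phi\ge1$ and $0<\delta<1$. Suppose all dimensions are polynomial in $n$, and all nonzero data have magnitude between $n^{-O(1)}$ and $n^{O(1)}$. Suppose each column $j$ is of one of two types:*

* *$\ell_j=0$, $c_j=0$, $\mathbf Q_j=0$ and $\mathbf P_j\ne0$;*
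* *$\ell_j\ge1$, $0\le c_j\le1$, and the nonzero entries of $\mathbf Q_j$ are one $+1$ and one $-1$.*

*Suppose also that $\|b\|_1\le\Phi$ and that $c\cdot z\le\Phi\|\mathbf Pz\|_\infty$ for all $z\ge0$. Then one can compute $z\ge0$, $y\ge0$, $\mu$ and $\psi$ with*

* *(a) $\|\mathbf Pz\|_\infty\le1+\delta$ and $\|\mathbf Ez\|_\infty\le\delta$;*
* *(b) $c+\mathbf Q^\top\psi+\mathbf E^\top\mu\le\mathbf P^\top y+\delta\ell$;*
* *(c) $\|y\|_1-b\cdot\psi\le c\cdot z-\|\mathbf Qz-b\|_1+\Phi/\log n$.*

*The depth is $\tilde O(1/\delta)$. If $\mathbf Q$ has $n_Q$ rows, the work is*
$$\tilde O\Big(|J|+\frac1\delta\Big(\mathrm{nnz}(\mathbf P)+\sum_{j:\,\mathbf P_j=0}\frac1{\ell_j}\Big)+\frac{n_Q}{\delta^3}\Big).$$

*Proof of Lemma 5.3.* Apply Fact 3.6 to each component of the undirected graph $M$. This gives a forest of node sets whose leaves are the network nodes. A node not touched by $M$ is its own root.

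Below, $S$ ranges over the non-root sets, $S^\uparrow$ is the parent of $S$, and $c_S\ge1$ counts the arcs of $M$ with exactly one end in $S$. Let $\mathrm{cov}(S)$ be the union, over the expanders that $S$ splits, of the smaller side. By (S2), $|\mathrm{cov}(S)|\le\gamma c_S$, and $\mathrm{cov}(S)$ contains an end of every arc of $A$ crossing $S$.

**The program.** The rows of $\mathbf Q$ are the nodes of the forest, and $b$ is zero on its internal nodes. The variables are:

* $x_e$ for $e\in A$, of the first type;
* $x_e$ for $e\notin A$, with length $\ell_e$;
* a second variable $u_e$ for $e\in H$, with length $1$ and reward $\hat c=T\Delta/|H|\in[1/(\gamma T),1]$;
* $\tau^+_S$ and $\tau^-_S$ for the forest arcs $S^\uparrow\to S$ and $S\to S^\uparrow$, with length $1$.

In the last three cases, the column of $\mathbf Q$ has $+1$ at the head and $-1$ at the tail. Only the variables $u_e$ have nonzero reward, and we write $u_e=0$ for $e\notin H$.

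The matrix $\mathbf P$ has a row $(x_e+u_e)/2$ for each vertex arc and a row $Tu_e$ for each $e\in H$. The corresponding rows of $\mathbf E$ are zero. For each $S$, the rows of $\mathbf P$ and $\mathbf E$ are, respectively,
$$\frac{\sum_{e\in A\text{ crossing }S}x_e+\tau^+_S+\tau^-_S}{4\gamma c_S}\qquad\text{and}\qquad\frac{\partial x_A(S)-\tau^+_S+\tau^-_S}{4\gamma c_S}.$$
Thus the forest flow stands in for the flow $x_A$ on $A$, and $\mathbf E$ makes the two agree across each $S$.

Apply Lemma 5.4 with $\Phi=2F$ and $\delta=1/(\gamma^4T)$. Write $y_e$ for the dual variable of a vertex arc, with $y_e=0$ on other arcs, and $w_e$ for that of the row $Tu_e$. Write $\nu_S$ and $\mu_S$ for the two dual variables of $S$, each divided by $4\gamma c_S$.

**The certificate.** For an arc $e$ from $v$ to $v'$, condition (b) gives
$$\begin{aligned}
\textstyle\sum_S\mu_S(\mathbf 1_S(v')-\mathbf 1_S(v))&\le\textstyle\sum_{S\text{ crossed by }e}\nu_S+y_e/2&&(e\in A),\\
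\psi_{v'}-\psi_v&\le y_e/2+\delta\ell_e&&(e\notin A),\\
\hat c+\psi_{v'}-\psi_v&\le y_e/2+Tw_e+\delta&&(e\in H).
\end{aligned}$$
On forest arcs it gives $|\psi_S-\psi_{S^\uparrow}-\mu_S|\le\nu_S+\delta$. Choose $\mu'_S$ within $\nu_S$ of $\mu_S$ and within $\delta$ of $\psi_S-\psi_{S^\uparrow}$. Define
$$\phi_v=\psi_{\mathrm{root}(v)}+\sum_{S\ni v}\mu'_S,\qquad p_v=2\sum_{S:\,v\in\mathrm{cov}(S)}\nu_S+\sum_{e\text{ leaving }v}y_e/2 .$$
Then $|\phi_v-\psi_v|\le\gamma\delta$, and $\phi=\psi$ at $s$ and $t$. The bound on $|\mathrm{cov}(S)|$ shows that $2\sum_vp_v+\sum_ew_e$ is at most the term $\|y\|_1$ in (c).

The slack of $(\phi,p)$ is nonnegative on $A$, at least $-3\gamma\delta\ell_e$ outside $A$, and at least $\hat c-Tw_e-3\gamma\delta$ on $H$. By (S1), $\mathcal C=(\phi,p)+3\gamma\delta\,\mathcal C_0$ is a certificate. The added gap is at most $3\gamma^2\delta n/T=o(\Delta)$. So (c) gives
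$$\mathrm{gap}(\mathcal C)+\sum_{e\in H}w_e+\|\mathbf Qz-b\|_1\le\hat c\sum_{e\in H}u_e+o(\Delta).\tag{2}$$
If the gap is negative, we are done. Otherwise each of the three terms on the left is at most $2\Delta$, because $u_e\le(1+\delta)/T$.

**The pseudoflow.** Let $\varrho=\mathbf Qz-b$ and $d=\partial(x+u)-b$. Consider the signed forest flow that sends $\partial x_A(S)-\tau_S^++\tau_S^-$ from $S^\uparrow$ to $S$. By (a), its absolute value on this arc is at most $4\gamma\delta c_S$. Its net inflow is $d-\varrho$ at leaves and $-\varrho$ at internal nodes.

Decompose this flow into paths from deficits to excesses, and discard the paths with an end at an internal node. The remaining flow has net inflow $d'$, supported on leaves and summing to zero on each tree, with
$$\|d-d'\|_1\le\|\varrho\|_1\le2\Delta,\qquad|d'(S)|\le4\gamma\delta c_S .$$

Fact 3.6 gives a signed flow $f$ on $M$ with $\partial f=-d'$ and $|f_e|\le4\gamma^2\delta$. Set $f$ to zero on the at most $T\mathcal E$ exceptional arcs of (S3). This changes $\partial f$ by at most $8\mathcal E/\gamma^2$ in $\ell_1$ norm. With $\vartheta=4/\gamma$, we now have $|f|\le\vartheta x^0$. Put
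$$x^*=\frac{x+u+\vartheta x^0+f}{1+\vartheta}.$$
Then $x^*\ge u/2\ge0$. On vertex arcs, $x^*\le2(1+\delta)+8\vartheta\le4$. The error of $x^*$ is at most $2\Delta+\vartheta\mathcal E+8\mathcal E/\gamma^2\le2\Delta+\mathcal E/2$.

**The two cases.** If at least $|H|/8$ arcs have $u_e\ge1/(8T)$, then (Covered) holds. Otherwise the right side of (2) is at most $(1/4+o(1))\Delta$. Then at most $(1/2+o(1))|H|$ arcs have $Tw_e\ge\hat c/2$, and the other arcs of $H$ have slack at least $\hat c/4$ in $\mathcal C$. The certificate $(4/\hat c)\,\mathcal C$ has gap at most $8\Delta/\hat c=8|H|/T$, so (Slack) holds. The cost is bounded in Section 5.4. ∎

### 5.3 Correctness

**Each phase is short.** The set removed from $R$ in an iteration of Step 2 has one of two forms. It consists of the arcs inside the parts of a node partition, or of the arcs $uv$ with $a_u\ge a'_v$ for two real vectors $a,a'$. There are $2^{O(n\log n)}$ such sets.

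Suppose $|R|>q$. By a Chernoff bound and a union bound, $q/2\le|H|\le2q$, and every such set that contains $|H|/16$ arcs of $H$ contains at least $|R|/64$ arcs of $R$. If $|R|\le q$, then $H=R$. In both cases of Probe, the removed set contains at least $|H|/16$ arcs of $H$. So Step 2 has $O(\log n)$ iterations.

**Each phase produces a state.** Every short arc outside $A'$ has slack at least $1$ in $\mathcal C'_0$, and the gap of $\mathcal C'_0$ is $O((n/T)\log^2n)$. This gives (S1). Property (S2) holds by construction.

The average pseudoflow has error at most $\mathcal E'=\mathcal E/2+2\Delta$. It is $\Omega(1/(T\log n))$ on each arc added to $M'$ in Step 2. Step 3 adds fewer than $T\Delta\le T\mathcal E'$ arcs. This gives (S3).

**Finding a linkage.** If no negative gap appears, then after $O(\log n)$ phases we have a pseudoflow $x^0$ of error at most $5\Delta=F/2$. Its outflow from $s$ exceeds its total excess at nodes other than $t$ by at least $F/2$.

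Extend $x^0/4$ to a circulation as follows. Send those excesses to a new node $o$, send the inflow of $o$ and of $t$ to a new node $o'$, and supply $s$ and all deficits from $o'$. Round by Fact 3.4 and decompose the flow on the original arcs into paths. At least $F/8-2$ of them go from $s$ to $t$. They are disjoint because each vertex arc carries at most one unit.

**Finding a separator.** Suppose $(\phi,p)$ has negative gap, so that $F(\phi_t-\phi_s)>2\sum_vp_v$. For $\phi_s<a<\phi_t$, let $S_a=\{v:|\phi_v-a|\le p_v\}$. This set contains neither $s$ nor $t$.

Every $s$-$t$ path has an arc $uv$ with $\phi_u\le a<\phi_v$. Its slack is nonnegative, so one of its ends lies in $S_a$. The average of $|S_a|$ over $a$ is less than $F$. We find a smallest $S_a$ by sorting and return the corresponding vertices.

### 5.4 Complexity Analysis

There are $O(n^2/T)$ short arcs, and each crosses at most $2\gamma$ forest sets. So $\mathrm{nnz}(\mathbf P)=\tilde O(n^2/T)$. Grouping arcs by length gives $\sum_e1/\ell_e=\tilde O(n^2/T)$. Also $n_Q/\delta^3=\tilde O(nT^3)=\tilde O(n^{7/4})$.

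Lemma 5.4 therefore takes $\tilde O(n^2)$ work and $\tilde O(T)$ depth. The other operations take $\tilde O(n^2)$ work and $\tilde O(1)$ depth, since the forest has height at most $\gamma$. There are $O(\log^2n)$ calls to Probe. This proves Lemma 4.2. ∎

## 6 The Solver (Proof of Lemma 5.4)

We use a proximal point method. Its regularizer combines Sherman's quadratic term [She17], also used for parallel transport in [JST19], with the weighted entropy of Boob, Sawlani and Wang [BSW19]. The latter needs a bound on the row loads $\mathbf Pz$. We show that the iterates maintain such a bound on their own.

### 6.1 Algorithm Description

Let $Z$ be a sufficiently large power of $n$, and put
$$\lambda=2\ln Z+2,\qquad W=\lambda^2,\qquad K=\lambda^5,\qquad N=\lceil8K^2\lambda/\delta\rceil.$$
Let $\mathbf B$ stack the matrices $\mathbf P$, $\mathbf E/K$ and $-\mathbf E/K$, and let $\bar{\mathbf B}$ stack three copies of $\mathbf P$. Let $\beta$ be $1$ on the first group of rows, the *packing rows*, and $0$ on the others. In this section $y$ has one coordinate for each row of $\mathbf B$. A column is *free* if $\mathbf P_j=0$.

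The domain consists of the points $w=(z,y,\psi)$ with $z>0$, $y\ge1/Z$, $\|\psi\|_\infty\le1$, and $z_j\ge1/Z$ for every column that is not free. Define
$$h(x)=x\ln(x/Z)-x,\qquad\theta(y)=K\ell+\bar{\mathbf B}^\top y,\qquad d(z)=|\mathbf Q|z+|b|+1/Z,$$
$$r(w)=\sum_j\theta_j(y)h(z_j)+K\sum_ih(y_i)+\frac12\sum_vd_v(z)\psi_v^2,$$
$$G(w)=\big(c+\mathbf Q^\top\psi-\mathbf B^\top y,\ \ \mathbf Bz-\beta,\ \ b-\mathbf Qz\big).$$

Start at $w_0=(1/Z,1/Z,0)$ and take $N$ steps. A step from $w$ to $w'$ solves $\nabla r(w')=\nabla r(w)+\frac14G(w')$, truncated at the boundary of the domain. Explicitly, with $\zeta=\ln(z'/z)$ and $\upsilon=\ln(y'/y)$,
$$K\upsilon=\bar{\mathbf B}(h(z)-h(z'))+\tfrac14(\mathbf Bz'-\beta),\tag{3}$$
$$d_v(z')\psi'_v=d_v(z)\psi_v+\tfrac14(b-\mathbf Qz')_v,\tag{4}$$
$$\theta_j(y')\zeta_j=(\theta_j(y)-\theta_j(y'))h'(z_j)+\tfrac12\sum_v|\mathbf Q_{vj}|(\psi_v^2-\psi_v'^2)+\tfrac14(c+\mathbf Q^\top\psi'-\mathbf B^\top y')_j.\tag{5}$$
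Each equation is solved for its own new coordinate, and the result is clipped to the domain. Consequently, each $z$- and $y$-coordinate of $\nabla r$ increases by at least the corresponding coordinate of $\frac14G(w')$. Also, for every $u$ in the domain,
$$\big\langle\nabla r(w')-\nabla r(w)-\tfrac14G(w'),\,u-w'\big\rangle\ge0.\tag{6}$$

Let $m(w)=\ell\cdot z+\|y\|_1$ and $\xi=1/(N\lambda^4)$. Section 6.3 solves (4) only approximately, with total residual $O(\xi)(m(w)+m(w'))$. We allow an error of this order in (6).

### 6.2 Correctness

We prove by induction that every iterate satisfies
$$\|\mathbf Pz\|_\infty\le W,\qquad m(w)\le4NW\Phi.\tag{7}$$
For large $Z$, these bounds imply $z,y\le Z/3$.

**The step exists.** Assume (7) at $w$. For $\|\zeta\|_\infty\le1$, compute $\upsilon$ from (3), $\psi'$ from (4), and then a new $\zeta$ from (5). We measure all changes in the $\ell_\infty$ norm. On columns that are not free, $-\lambda\le h'\le0$ throughout this range. On free columns, the first term of (5) vanishes.

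As functions of $\zeta$, the vector $\upsilon$ is $O(W\lambda/K)$-Lipschitz and $\psi'$ is $O(1)$-Lipschitz. Since $|\mathbf B|\le\bar{\mathbf B}$, the new $\zeta$ is $O(\lambda)$-Lipschitz in $\upsilon$. Since $\theta\ge K\ell$, it is $O(1/K)$-Lipschitz in $\psi'$.

The composed map is therefore $O(W\lambda^2/K)=O(1/\lambda)$-Lipschitz, and it sends $0$ to a vector of norm at most $1/4+o(1)$. So it is a contraction of the unit ball, and $O(\log n)$ iterations compute its fixed point. The new point lies in the convex region $\Omega$ of the domain where $\|\mathbf Pz\|_\infty\le3W$ and $z,y\le Z$.

**Variables grow slowly.** Let $\zeta^+=\max(0,\max_j\zeta_j)$. We claim that $\zeta^+=O(1/K)$.

Put $\epsilon_i=1$ on packing rows and $\epsilon_i=1/K$ on the others. For a column that is not free, $h(z_j)-h(z'_j)\le2\lambda z_j\zeta^+$. So (3) gives
$$\lambda\upsilon_i\le\frac{2W\lambda^2\zeta^++W\lambda\epsilon_i}K\le\frac{\zeta^+}2+\frac{\epsilon_i}4 .$$
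Take $j$ with $\zeta_j=\zeta^+>0$. Then (5) holds without clipping. Since $y_i'-y_i\le y_i'\upsilon_i$, its first term is at most $\sum_i\bar{\mathbf B}_{ij}y'_i(\zeta^+/2+\epsilon_i/4)$.

On packing rows, the contribution of $\epsilon_i/4$ is cancelled by $-\frac14\mathbf B^\top y'$. On the other rows, both contributions are $O(\bar{\mathbf B}_{ij}y_i'/K)$. The remaining terms of (5) are $O(\ell_j)=O(\theta_j(y')/K)$. Dividing by $\theta_j(y')$ gives $\zeta^+\le\zeta^+/2+O(1/K)$, as claimed.

**The load bound and (a).** On $\Omega$, the derivative $\partial r/\partial y_i=Kh'(y_i)+(\bar{\mathbf B}h(z))_i$ lies in $[-2K\lambda,0]$. Hence, over any interval of steps,
$$\sum_t(\mathbf Bz_t-\beta)_i\le8K\lambda.\tag{8}$$
Suppose the load of a packing row exceeds $W$ after the current step. It started below $1$ and grows by a factor at most $1+O(1/K)$ per step. So it was at least $W/2$ during the last $\Omega(K)$ steps. Then (8) gives $KW=O(K\lambda)$, which is false. This proves the first half of (7).

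Applied to all $N$ steps, (8) shows that the average $\bar z$ satisfies (a).

**Convexity.** We bound the mixed terms of the Hessian of $r$ on $\Omega$, in a direction $(\dot z,\dot y,\dot\psi)$, using
$$2\lambda|\dot y_i\dot z_j|\le\frac{y_i\dot z_j^2}{z_j}+\frac{\lambda^2z_j\dot y_i^2}{y_i},\qquad2|\dot\psi_v\dot z_j|\le z_j\dot\psi_v^2+\frac{\dot z_j^2}{z_j}.$$
Sum these with weights $\bar{\mathbf B}_{ij}$ and $|\mathbf Q_{vj}|$. Since $3W\lambda^2\le K/2$, the Hessian form is at least
$$\frac K2\Big(\sum_j\frac{\ell_j\dot z_j^2}{z_j}+\sum_i\frac{\dot y_i^2}{y_i}\Big).$$
So the divergence $D(u,w)=r(u)-r(w)-\langle\nabla r(w),u-w\rangle$ is nonnegative on $\Omega$.

Now take $u=(1/Z,1/Z,\psi^*)$ with $\|\psi^*\|_\infty\le1$. The Hessian bound and the inequality $a\ln(a/x)-a+x\ge x/2-a$ give $D(u,w)\ge m(w)-1$. Direct evaluation gives $D(u,w_0)\le\Phi$.

**The mass bound and (c).** By (6) and $D(w',w)\ge0$, each step satisfies
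$$\tfrac14\langle G(w'),u-w'\rangle\le D(u,w)-D(u,w')+O(\xi NW\Phi).$$
In $\langle G(w'),w'\rangle$ the bilinear terms cancel. Terms with a factor $1/Z$ are negligible. Summing the first $k$ steps gives
$$\frac14\sum_{t=1}^k\big[\psi^*\!\cdot(b-\mathbf Qz_t)-c\cdot z_t+\beta\cdot y_t-b\cdot\psi_t\big]+D(u,w_k)\le\Phi+O(NW\Phi/\lambda^4).\tag{9}$$
Take $\psi^*=0$, and use $c\cdot z_t\le W\Phi$ and $b\cdot\psi_t\le\Phi$. This gives the second half of (7) and completes the induction.

Next take $k=N$ and $\psi^*=\mathrm{sign}(b-\mathbf Q\bar z)$. The averages satisfy
$$\beta\cdot\bar y-b\cdot\bar\psi\le c\cdot\bar z-\|\mathbf Q\bar z-b\|_1+O(\Phi/\lambda^2).$$

**Condition (b).** The derivative $\partial r/\partial z_j$ starts at no less than $-\lambda\theta_j(y_0)$ and ends at no more than $\ell_j$. Therefore
$$(c+\mathbf Q^\top\bar\psi-\mathbf B^\top\bar y)_j\le\frac{4(\lambda\theta_j(y_0)+\ell_j)}N\le\delta\ell_j+\frac{(\mathbf P^\top\mathbf 1)_j}Z .$$
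Write $\bar y=(y^0,y^+,y^-)$ according to the three groups of rows. The outputs $\bar z$, $y^0+1/Z$, $\mu=(y^--y^+)/K$ and $\bar\psi$ satisfy (a)–(c).

### 6.3 Complexity Analysis

Columns that are not free are stored explicitly and cost $\tilde O(\mathrm{nnz}(\mathbf P))$ per step. A free column has $c_j=0$, and (5) sums to
$$K\ell_j\ln(Zz_{t,j})=\frac14\sum_{k\le t}(\mathbf Q^\top\psi_k)_j-\frac12\sum_v|\mathbf Q_{vj}|\psi_{t,v}^2 .$$
So its value can be evaluated on demand from the running sum of $\psi$. It changes by a factor less than $2$ during any $\ell_j$ steps.

Group the free columns by the power of two $L$ with $L\le\ell_j<2L$. Recompute and store the values of group $L$ every $L$ steps. This costs $\tilde O(1+N/\ell_j)$ per column in total.

Free columns affect the other variables only through the inflow and outflow sums in (4). In each step, for each row, group and sign, draw $O(\xi^{-2}\log n)$ columns with probabilities proportional to their stored values. Replace the sums by their importance-sampling estimates. The contraction bounds are unchanged, and only the sampled free columns need to be evaluated.

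The old point and the exact next point do not depend on these samples. By a Chernoff bound, the estimates have relative error at most $\xi$ at both points. So the exact fixed point is an $O(\xi)$-approximate fixed point of the sampled map, and the two fixed points differ by $O(\xi)$ in every coordinate of $\zeta$. The estimates thus have relative error $O(\xi)$ at the computed point as well. This is the residual allowed in Section 6.1.

Sampling costs $\tilde O(n_QN^2)$ per step, and each step has depth $\tilde O(1)$. Since $N=\tilde O(1/\delta)$, the lemma follows. ∎

## 7 Few Disjoint Paths (Proof of Lemma 4.3)

Give each arc an independent random value in a large prime field, and let $\mathbf A$ be the resulting adjacency matrix. The *path matrix* $(I-\mathbf A)^{-1}$ sums the products of these values over paths. If $|X|=|Y|$, its $(X,Y)$ minor is a nonzero polynomial exactly when there is a linkage of size $|X|$ [Lin73]. By the Schwartz–Zippel lemma, all zero tests below are correct with high probability.

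**Lemma 7.1.** *In a DAG with $n'=O(n)$ vertices, any $O(\sqrt n)$ rows or columns of the path matrix can be computed in $n'\cdot n^{1+o(1)}$ work and $n^{1/4+o(1)}$ depth.*

*Proof.* Invert the diagonal blocks of size $n^{3/4}$ of the triangular matrix $I-\mathbf A$ in parallel. This costs $n'\cdot n^{15/16+o(1)}$. Then solve the triangular system recursively: solve one half, multiply by the off-diagonal block, and solve the other half. Stop at the inverted blocks. This makes $O(n^{1/4})$ products in sequence.

A product with a $k\times k$ block splits into $O(\sqrt{n/k})$ products with $\sqrt k$ rows. By Fact 3.2, it costs $\sqrt{n/k}\,k^2n^{o(1)}\le k\,n^{1+o(1)}$. Each level of the recursion has $O(n'/k)$ such products. ∎

**Algorithm.** Add $f$ new sources joined to all of $X$, and $f$ new sinks joined from all of $Y$. Use Lemma 7.1 and binary search to find the largest $f\le\lceil\sqrt n\rceil$ for which they can be fully linked.

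A subproblem $(X,I,Y)$ consists of an interval $I$ of the order, sources $X$ preceding $I$, and sinks $Y\subseteq X\cup I$. Only arcs with head in $I$ are kept, and a linkage of size $|X|=|Y|\le f$ is promised. Output each vertex of $X\cap Y$ as a trivial path and delete it. Now $|X|\le|I|$, and the case $|I|\le1$ is immediate.

Otherwise split $I$ into halves $I_1,I_2$ and put $J=X\cup I_1$. We seek a set $U\subseteq J$ of size $|X|$ such that $X$ is linked to $U$ inside $J$, and $U$ is linked to $Y$ using arcs with head in $I_2$. The last vertices in $J$ of the promised paths form such a set. Given any such $U$, solve $(X,I_1,U)$ and $(U,I_2,Y)$ in parallel and concatenate the paths.

**Finding $U$.** For $j\in J$, Lemma 7.1 gives the vector $a_j$ of path sums from $X$ to $j$ in the first graph, and the vector $a'_j$ of path sums from $j$ to $Y$ in the second. It suffices to find a *common base*, meaning a set of indices on which both families are bases.

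By the Cauchy–Binet formula, a set $J'$ contains a common base exactly when $\mathbf M=\sum_{j\in J'}d_ja_ja_j'^\top$ is nonsingular for random $d_j$. Call $j$ *essential* if $J'-j$ contains no common base. This is equivalent to $d_ja_j'^\top\mathbf M^{-1}a_j=1$. So we can test $J'$ and find all its essential elements in $|J|f^{5/4+o(1)}$ work and $\tilde O(1)$ depth.

We now follow [KUW88]. Start with $J'=J$. In each round, order the inessential elements randomly. Use binary search to delete the longest prefix whose removal leaves a common base. Stop when all elements are essential, at which point $J'$ is a common base.

**Complexity.** Each round deletes at least one element. Suppose a round starts with $k\ge2\sqrt f$ inessential elements, and reveal their order one at a time. Suppose that so far fewer than $k/(2\sqrt f)$ have been deleted and fewer than $\sqrt f/2$ have become essential. Then the next element is essential with probability at most $\sqrt f/k$.

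So, with probability at least $1/2$, the round deletes $\lfloor k/(2\sqrt f)\rfloor$ elements or creates $\sqrt f/2$ essential ones. Essential elements stay essential, and there are at most $f$ of them. Hence there are $O(\sqrt f\log n)=\tilde O(n^{1/4})$ rounds with high probability.

The recursion has $O(\log n)$ levels, and the intervals at one level are disjoint. At each level, the searches cost $nf^{7/4+o(1)}\le n^{15/8+o(1)}$ and the path matrices cost $n^{2+o(1)}$. ∎

## Appendix A: The Decomposition (Proof of Lemma 4.5)

Put $c=\epsilon^{-2}$. We maintain an ordered list of pieces, initially just $V$, and a set $Z'$, initially empty. A piece with at most one vertex of $Z$ is final.

**Algorithm.** In each stage, every other unfinished piece $C$ plays the game of Fact 3.7. It uses two tokens for each of its $k=|Z\cap C|$ terminals.

For each bisection and each of its two directions, build the following instance. Take $c$ copies of each vertex of $C$, with arcs between all copies of the ends of each arc of $G[C]$. Join each source token to all copies of its terminal, and join all copies of a terminal to each of its sink tokens.

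Solve the instances of all pieces together, using Lemma 3.1 and one call to the $\rho$-solver. Each piece receives a linkage $\mathcal P$ and a cut $(L,S,R)$. The differences $|S|-|\mathcal P|$ are nonnegative and sum to $O(\rho cN)$. Apply the first case that holds.

1. **$|S|-|\mathcal P|>\epsilon k/2$.** Move $Z\cap C$ to $Z'$ and declare the piece final.
2. **$|\mathcal P|\ge(1-\epsilon)k$.** Complete the pairs linked by $\mathcal P$ to a bijection, using at most $\epsilon k$ *fake* pairs. If both directions succeed, the two bijections form the permutation for this round.
3. **Otherwise, $|S|<(1-\epsilon/2)k$.** Move to $Z'$ the at most $k/c$ vertices all of whose copies lie in $S$. Let $C_L$ be the vertices with a copy in $L$, and let $C_R$ be the rest. No arc goes from $C_L$ to $C_R$. Replace $C$ by $C_R,C_L$ in this order. They start new games in the next stage.

A piece that completes all $r$ rounds is final. Its permutations define a lazy random walk of $r$ steps. Fix one token for each terminal. Move the terminal to $Z'$ if the forward or the reversed walk from this token uses a fake pair with probability more than $1/10$. Both walks preserve the uniform distribution, so this moves $O(r\epsilon k)$ terminals.

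**Size and complexity.** In case 3, at least $\epsilon k/2$ source tokens lie in $L$, and their terminals are not in $C_R$. At least $\epsilon k/2$ sink tokens lie in $R$, and their terminals are not in $C_L$. Each new piece therefore has at most $(1-\epsilon/4)k$ terminals. So there are $O(\epsilon^{-1}\log n)$ stages and $\tilde O(1/\epsilon)$ solver calls.

Case 1 adds $O(\rho cN/\epsilon)$ vertices per call. Case 3 adds at most $|Z|/c$ per stage. Completed games add $O(r\epsilon|Z|)$ in total. This gives the bound on $|Z'|$, and (Order) holds by construction.

**Routing.** Let $a,a'$ be surviving terminals of one piece. Consider the endpoint distributions of the forward walk from $a$ and the reversed walk from $a'$, counting only walks without fake pairs. Each has mass at least $9/10$ and is at most $1+o(1)$ times the uniform distribution. So their pointwise minimum has mass at least $1/2$.

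Sample a token in proportion to this minimum. Then sample the two walks conditioned on ending at that token and using no fake pair. This takes $\tilde O(N)$ work per pair by dynamic programming over the $r$ rounds. Together the two walks lead from $a$ to $a'$.

The law of each sampled walk is at most twice the law of the unconditioned walk. By double stochasticity, each matched pair of tokens is used $O(w)$ times in expectation, and hence $O(w+\log n)$ times with high probability. Replace each use by its stored path. The stored paths visit each vertex of $G$ at most $2rc$ times, so the resulting walks visit it $\tilde O(w/\epsilon^2)$ times. ∎
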